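# Recurrence of random walks on homogeneous spaces from every starting point

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a non-compact simple Lie group, $\Lambda$ an arbitrary discrete subgroup, and $\mu$ a compactly supported probability measure whose support generates a Zariski-dense subgroup $\Gamma_\mu$. We prove a pointwise Hopf–Tsuji–Sullivan theorem for the $\mu$-walk on $\Lambda\backslash G$. According to the geometry of the space, trajectories either escape to infinity, or equidistribute towards the Haar measure in the sense of the ratio ergodic theorem. This holds from *every* starting point if $\Gamma_\mu$ is not discrete, and outside a set of Hausdorff dimension zero in general. In the discrete case, the exceptional set can be residual.

**Mathematics Subject Classification:** 22E40, 37A40, 37H15.

**Key words:** Homogeneous spaces, Random walks, Infinite volume, Recurrence, Entropy.

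## 1. Introduction

Two kinds of theorems describe random walks on a quotient of a simple Lie group. The first kind applies to all discrete subgroups and to *almost every* starting point. It goes back to Hopf, Tsuji, Sullivan and Kaimanovich, who related Brownian motion to the geodesic flow. After work of Conze–Guivarc'h on abelian covers [CG], Bénard [B1] proved that in rank one, a Zariski-dense walk with a first moment is recurrent and ergodic if the geodesic flow is, and transient otherwise.

The second kind applies to *every* starting point, in finite volume. Benoist and Quint [BQ1] proved that trajectories equidistribute unless they start on a finite orbit. Bénard and He [BH] obtained convergence in law, with effective estimates.

In infinite volume, a dichotomy at every point is known for spread out measures [HR, Pr], and the drift at every point is known on certain abelian covers [B2]. Harris theory, which handles spread out measures, does not apply to a finitely supported walk, since such a walk stays in a countable set. This paper proves a theorem of the second kind for arbitrary discrete subgroups.

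Let $G$ be a connected non-compact simple real Lie group with finite center, $\Lambda\subseteq G$ a discrete subgroup, $X=\Lambda\backslash G$, and $\lambda$ a Haar measure on $X$. We call $X$ *recurrent* if $\Lambda$ is a lattice, or if $G$ has rank one and the geodesic flow is recurrent. Otherwise we call $X$ *transient*.

Let $\mu$ be a compactly supported probability measure on $G$ whose support generates a Zariski-dense subgroup $\Gamma_\mu$. Given independent increments $b_i$ of law $\mu$, write $g_n=b_1\cdots b_n$ and $x_n=xg_n$. We call $x\in X$ *typical* if the following holds almost surely.

* If $X$ is transient: $(x_n)$ eventually leaves every compact set.
* If $X$ is recurrent: for all $f_1,f_2\in C_c(X)$ with $f_2\ge0$ and $f_2\neq0$,
$$\sum_{k\ge0} f_2(x_k)=\infty,\qquad \frac{\sum_{k<n}f_1(x_k)}{\sum_{k<n}f_2(x_k)}\longrightarrow\frac{\lambda(f_1)}{\lambda(f_2)}.$$

**Theorem A (Recurrence criterion at every point).** *If $\Gamma_\mu$ is not discrete, then every point of $X$ is typical.*

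For example, let $\mu$ be carried by two matrices generating a dense subgroup of $PSL_2(\mathbb R)$. On the unit tangent bundle of a $\mathbb Z^2$-cover of a compact hyperbolic surface, almost every trajectory from any given point is dense. On a $\mathbb Z^3$-cover it goes to infinity. We need no symmetry, Diophantine condition or bound on the geometry of $X$. Unlike [B1], we require compact support.

If $\Gamma_\mu$ is discrete there may be exceptions, as the case $\Gamma_\mu=\Lambda$ shows.

**Theorem B (Exceptional points).** *In all cases, the non-typical points form a set of Hausdorff dimension zero.*

In finite volume the exceptions are the finite orbits [BQ1]. In general they need not have discrete orbits: we construct a transient space in which a Baire generic point is recurrent and has a non-discrete orbit.

**Corollary C.** *Assume $X$ is recurrent. If $\Gamma_\mu$ is not discrete, every $\mu$-stationary Radon measure on $X$ is a multiple of $\lambda$. If $\Gamma_\mu$ is discrete, this holds for the stationary Radon measures that vanish on sets of dimension zero.*

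**Organization of the paper.** Section 2 introduces a non-concentration condition on the starting point and shows that it holds at the points claimed. Section 3 proves an $L^2$ regularity estimate for the Poisson equation. Section 4 shows that a weakly non-concentrated walk acquires almost full dimension. Section 5 deduces the theorems. Section 6 is an appendix containing the example.

## 2. Dispersive starting points

### 2.1 Notations and strategy

Set $D=\dim G$ and $S=\operatorname{supp}\mu$. Equip $\mathfrak g$ with a scalar product defined by a Cartan involution, to be chosen in Lemma 3.1. It gives a left invariant metric on $G$, a distance $d$ on $X$, and the normalization of $\lambda$. We scale it so that the ball of radius $10$ is as small a neighborhood of the identity as needed. Fix $\kappa\geq1$ with $\|\operatorname{Ad}g^{\pm1}\|\le e^\kappa$ on $S$. Put
$$\iota(x)=\min\big(1,\inf\{|v|:v\ne0,\ x\exp v=x\}\big),\qquad q_x(n,\rho)=\sup_{y\in X}\mathbb P\big(d(x_n,y)\le\rho\big).$$
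We call $x$ *dispersive* if $q_x(n,e^{-n^5})$ decays faster than every power of $n$.

**Proposition 2.1.** *If $\Gamma_\mu$ is not discrete, every point is dispersive.*

**Proposition 2.2.** *The non-dispersive points form a set of Hausdorff dimension zero.*

**It then remains to show that dispersive points are typical.** We first show that the law of $x_n$ has almost full dimension at each scale $n^{-A}$. Passing from positive to high dimension is a step of the scheme of [BFLM, BH]. Where these works use projection theorems, we use a convexity property of Gaussian entropy. Their final step, a spectral gap, is not available here, and returns may be arbitrarily rare. Instead we show that suitable hitting probabilities are Hölder in $L^2$, uniformly in the time horizon. They can then be mollified along the trajectory with summable errors. Their values almost everywhere thus determine the behavior of the walk from $x$.

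### 2.2 The thin part and the diagonal

The next lemma adapts the Margulis functions of [EM, BQ1, GLM].

**Lemma 2.3.** *There are $\alpha\in(0,1]$ and $\alpha'>0$ such that for all $x\ne y$ and $n$,*
$$\mathbb E\,\iota(xg_n)^{-\alpha}\ll\iota(x)^{-\alpha},\qquad \mathbb E\,d(xg_n,yg_n)^{-\alpha}\ll e^{-\alpha'n}d(x,y)^{-\alpha}+\iota(x)^{-\alpha}.$$

*Proof.* For $\xi$ in the flag variety, let $\mathfrak p_\xi$ be the Lie algebra of its stabilizer. Let $\mathfrak n\neq0$ be a nilpotent subalgebra. We claim that $\mathfrak n\cap\mathfrak p_\xi=0$ outside a proper subvariety. The Zariski closure of $\operatorname{Ad}\exp\mathfrak n$ is the direct product of a torus and a unipotent group. As $\mathfrak p_\xi$ is stable under Jordan decomposition, we may treat the factors separately. A faithful torus action is generically free, and a unipotent subgroup acts freely on an open Bruhat cell. This proves the claim.

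Write a Cartan decomposition $g_n=k_n\exp(t_n)l_n$, and let $\xi_0$ be the standard flag. Almost surely, $t_n/n$ converges to a fixed interior point of the Weyl chamber, and $k_n\xi_0$ converges to a flag whose law gives no mass to proper subvarieties ([BQ2, Proposition 10.1, Theorem 10.9], [B1, §2.2]). With the minimum taken over positive roots,
$$|\operatorname{Ad}(g_n^{-1})v|\ge e^{\min_\beta\beta(t_n)}\operatorname{dist}(v,\mathfrak p_{k_n\xi_0}).$$
Let $\ell(g,\mathfrak n)$ be the minimum of $|\operatorname{Ad}(g^{-1})v|$ over unit vectors of $\mathfrak n$. Nilpotent subalgebras form a compact set, and $|\log\ell(g_n,\mathfrak n)|\le\kappa n$. So for some $k$, we have $\mathbb E\log\ell(g_k,\mathfrak n)\ge1$ for all $\mathfrak n$. For small $\alpha$ this gives $\mathbb E\,\ell(g_k,\mathfrak n)^{-\alpha}\le\theta<1$.

By the Zassenhaus–Kazhdan–Margulis lemma [Ra, Chapter VIII], the vectors $v$ with $|v|<1$ and $x\exp v=x$ lie in a nilpotent subalgebra $\mathfrak n_x$. For $g\in S^k$, either $\iota(xg)\ge e^{-\kappa k}$ or $\iota(xg)\ge\ell(g,\mathfrak n_x)\iota(x)$. Hence $\mathbb E\,\iota(xg_k)^{-\alpha}\le\theta\iota(x)^{-\alpha}+O(1)$.

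Next set $d'(x,y)=\min(1,\inf\{|v|:y=x\exp v\})\asymp\min(1,d(x,y))$. If $d'(xg,yg)<e^{-\kappa k}\iota(x)/3$, then $d'(xg,yg)=|\operatorname{Ad}(g^{-1})v|$, where $v$ is the unique vector with $y=x\exp v$ and $|v|<\iota(x)/3$. Taking $\mathfrak n=\mathbb Rv$ gives
$$\mathbb E\,d'(xg_k,yg_k)^{-\alpha}\le\theta d'(x,y)^{-\alpha}+O(\iota(x)^{-\alpha}).$$
Iterate the two inequalities. ∎

**Corollary 2.4.** *If $x$ is dispersive, there is $K$ such that for every $A$ and all large $n$, one has $q_x(n,\rho)\le K\rho^{\alpha/2}$ for all $\rho\ge n^{-A}$.*

*Proof.* Let $k=\lfloor n^{1/10}\rfloor$. Take an independent copy $x_k'$ of $x_k$, and an independent $g$ of law $\mu^{*(n-k)}$. By Cauchy–Schwarz and Lemma 2.3,
$$q_x(n,\rho)^2\le\mathbb P(d(x_kg,x'_kg)\le2\rho)\le q_x(k,e^{-k^5})+O_x\big(\rho^\alpha(1+e^{\alpha\sqrt n-\alpha'(n-k)})\big).\qquad∎$$

### 2.3 Non-discrete groups

We use the Solovay–Kitaev theorem [KSV] in the following form. If $\Gamma_\mu$ is dense, there are finitely many open sets $U_i$ meeting $S$ such that, for any $s_i\in U_i$ and small $t$, the words in the $s_i^{\pm1}$ of length at most $|\log t|^{O(1)}$ are $t$-dense in the unit ball.

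Recall the reason. As $\mathfrak g=[\mathfrak g,\mathfrak g]$, an element of size $t$ is, up to $O(t^{3/2})$, a bounded product of commutators of elements of size $O(t^{1/2})$. Moving these elements by $t$ changes the product by $O(t^{3/2})$. So multiplying the word length by a constant improves the precision from $t$ to $O(t^{3/2})$. The iteration can start once a fixed precision is reached, which is an open condition on the generators.

The argument below is an approximate version of the Coulhon–Saloff-Coste inequality [CS].

*Proof of Proposition 2.1.* A non-discrete Zariski-dense subgroup of $G$ is dense. Suppose that $q_x(n,e^{-n^5})> n^{-A}$ for some fixed $A$ and arbitrarily large $n$. Let $\nu_k$ be the law at time $k$ of the walk from $x$ driven by $(\delta_1+\mu)/2$, and set $\mathcal N_k(t)=\nu_k^{\otimes2}\{d\le t\}$.

The measure $(2n+1)\nu_{2n}$ dominates the law of $x_n$. Pulling back a ball of large mass by a suitable product of increments, we get
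$$\mathcal N_k(e^{-n^5/2})\ge n^{-A'}\quad(k\le2n),\qquad A'=2A+3.$$
So the monotone function $\sum_{k\le 2n}\log\mathcal N_k$ varies by $O(n\log n)$ on $[e^{-n^5/2},1]$. By pigeonholing, this interval contains some $[e^{-n}\rho,e^n\rho]$ with
$$\mathcal N_k(e^n\rho)\le(1+n^{-2})\,\mathcal N_k(e^{-n}\rho)\qquad(k\le2n).\tag{1}$$
Put $a_k=\mathcal N_k(\rho)$. Choose $k<2n$ with $a_{k+1}\ge(1-O(\log n/n))a_k$, and write $\nu=\nu_k$.

Let $(z_j)$ be a maximal $\rho$-separated set in $X$. Normalize $((2-d(y,z_j)/\rho)_+)_j$ to a unit vector $\xi_y\in\ell^2$, and set $\Xi(\nu')=\int\xi_y\,d\nu'(y)$. The map $y\mapsto\xi_y$ is $O(1/\rho)$-Lipschitz, and $\xi_y\perp\xi_{y'}$ if $d(y,y')\ge4\rho$. Thus, when $\|\operatorname{Ad}h^{\pm1}\|\le e^{n/2}$,
$$\langle\xi_{yh},\xi_{y'h}\rangle=1_{d(y,y')\le\rho}+O(e^{-n/2})\quad\text{unless }e^{-n}\rho<d(y,y')\le e^n\rho.\tag{2}$$
By (1) and (2), $\|\Xi(\nu_jh)\|^2=(1+O(n^{-2}))a_j$. Convexity and the parallelogram identity give
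$$(1-O(n^{-2}))a_{k+1}\le(1+O(n^{-2}))a_k-\tfrac14\int\|\Xi(\nu g)-\Xi(\nu)\|^2d\mu(g).$$
Since $(\nu*\mu)\otimes\nu\le4\nu_{k+1}^{\otimes2}$, (1) and (2) also control the cross terms $\langle\Xi(\nu gh),\Xi(\nu h)\rangle$. We obtain
$$\int\sup_h\|\Xi(\nu gh)-\Xi(\nu h)\|^2\,d\mu(g)\ll a_k\frac{\log n}n,$$
with the supremum over $\|\operatorname{Ad}h^{\pm1}\|\le e^{n/3}$.

Choose $s_i\in U_i\cap S$ at which the integrand is $O(a_k\log n/n)$. For a word $w$ of length at most $n^{1/3}$, telescoping gives $\|\Xi(\nu w)-\Xi(\nu)\|^2=o(a_k)$. Hence
$$\nu^{\otimes2}\{(y,y'):d(yw,y')\le4\rho\}\ge n^{-A'}/2.\tag{3}$$
Let $t=n^{-(A'+1)/\alpha}$, so that $\nu\{\iota\le10t\}\ll n^{-A'-1}$ by Lemma 2.3. Solovay–Kitaev provides at least $n^{A'+1}$ such words in the ball of radius $t$, mutually $t^3$ apart. As $\rho\le e^{-n}$, the corresponding events (3) are disjoint on $\{\iota(y)>10t\}$. Their total mass there exceeds $1$, a contradiction. ∎

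### 2.4 The exceptional set

**Lemma 2.5.** *There is $c>0$ such that for large $n$ and all non-zero $v,v'\in\mathfrak g$, the angle between $\operatorname{Ad}(g_n^{-1})v$ and $v'$ is at most $e^{-2n}$ with probability at most $e^{-cn}$.*

*Proof.* Let $q(v)$ be the squared norm of the projection of $v$ to the highest restricted root space. The line $\mathbb Rq$ is stable under a minimal parabolic subgroup. So the translates of $q$ span a proximal irreducible representation $V$. Evaluation defines a smooth equivariant map $\mathbb P(\mathfrak g)\to\mathbb P(V^*)$. It is defined everywhere because $\mathfrak g$ is irreducible. In a proximal strongly irreducible representation, the probability that $n$ steps send a given line within $e^{-n}$ of a given hyperplane is uniformly exponentially small [BQ2, Chapter 14]. Apply this in $V^*$. ∎

*Proof of Proposition 2.2.* Fix $A$ and a compact set. Let $E_n$ consist of its points with $q_x(n,e^{-n^5})>n^{-A}$. For $x\in E_n$, the event $\mathcal A_x=\{(g,g'):d(xg,xg')\le2e^{-n^5}\}$ has $(\mu^{*n})^{\otimes2}$-measure at least $n^{-2A}$.

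Suppose $x'=x\exp v$ with $e^{-n^4}\le|v|\le3e^{-n^2}$. As $\iota(xg)\gg e^{-\kappa n}$, on $\mathcal A_x\cap\mathcal A_{x'}$ we have
$$|\operatorname{Ad}(g^{-1})v-\operatorname{Ad}(g'^{-1})v|\ll e^{-n^5}.$$
By Lemma 2.5 this has probability at most $e^{-cn}$. By inclusion–exclusion, an $e^{-n^4}$-separated subset of $E_n$ has at most $2n^{2A}$ points in each ball of radius $e^{-n^2}$. So $E_n$ is covered by $e^{O(n^2)}$ balls of radius $e^{-n^4}$, and $\limsup E_n$ has dimension zero. Take a countable union over $A$ and the compact sets. ∎

## 3. Regularity for the Poisson equation

On $L^2(X)$, set $\pi(g)u(x)=u(xg)$ and $P=\int\pi(g)\,d\mu(g)$. For real $u$, put
$$\mathcal E(u)=\langle(1-P)u,u\rangle=\tfrac12\int\|\pi(g)u-u\|_2^2\,d\mu(g),\qquad \omega_u(t)=\sup_{|v|\le t}\|\pi(\exp v)u-u\|_2.$$
Fix a smooth radial probability density $\phi$ supported in the unit ball of $\mathfrak g$. The mollifier $\Phi_r=\int\phi(v)\pi(\exp rv)\,dv$ is a self-adjoint contraction.

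### 3.1 Choice of the scalar product

Write $\Theta_g=\frac12\log(\operatorname{Ad}g\,{}^t\!\operatorname{Ad}g)$. For a symmetric matrix $\Sigma$, let $\Sigma^\circ$ be its traceless part and $\|\Sigma\|$ its Hilbert–Schmidt norm. We use the same norm for commutators.

**Lemma 3.1.** *There are $m\ge1$ and a Cartan involution such that, with $\eta=\mu^{*m}$:*

1. *$S^{-m}S^m$ and $S^mS^{-m}$ generate Zariski-dense subgroups;*
2. *$\int\Theta_g\,d\eta(g)=0$;*
3. *$\|\Sigma^\circ\|^2\ll\int\|[\Sigma,\Theta_g]\|^2d\eta(g)$ for all symmetric $\Sigma$.*

*Proof.* Let $\varrho=\operatorname{Ad}\otimes\operatorname{Ad}$ and $E_j=\operatorname{span}\varrho(S^j)$. The dimension of $E_j$ is non-decreasing, hence constant from some $m$ on. Then $E_{m+j}=\varrho(s)E_m$ for all $s\in S^j$. So $E_m$ is invariant under the group $\Delta$ generated by $\bigcup_jS^{-j}S^j$. Since $s^{-1}\Delta s\subseteq\Delta$ for $s\in S$, the Zariski closure of $\operatorname{Ad}\Delta$ is normal. It is non-trivial, so $\Delta$ is Zariski-dense and $E_m=\operatorname{span}\varrho(G)$.

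Thus a homogeneous quadratic relation in $\operatorname{Ad}g$ which holds on a translate of $S^m$ holds on $G$. In particular $\operatorname{Ad}\langle S^{-m}S^m\rangle$ is irreducible and preserves no scalar product. The Lie algebra of its Zariski closure is then a non-zero invariant subspace, hence all of $\mathfrak g$. The two groups in (1) are conjugate, so (1) follows.

Likewise, if $\Sigma$ commutes with $\Theta_g$ for $g\in S^m$, it commutes with every $\operatorname{Ad}g\,{}^t\!\operatorname{Ad}g$, hence with $\operatorname{Ad}G$. It is therefore scalar. This gives (3), for any Cartan involution.

For (2), we need a zero of the vector field $o\mapsto\int\log_o(go)\,d\eta(g)$ on the symmetric space. Fix $o_0$ and let $r=d(o,o_0)$. By (1), $S^m$ fixes no point at infinity. So the convex function $\int d(o,go)\,d\eta$ is proper, and is $\gg r$ for large $r$. Non-positive curvature gives
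$$2\langle\log_o(go),\log_oo_0\rangle\ge d(o,go)^2+r^2-d(go,o_0)^2\ge d(o,go)^2-O(r).$$
The field therefore points inward on a large sphere, and Brouwer's theorem gives a zero. ∎

### 3.2 Almost invariant vectors

The next lemma is related to Shalom's spectral gap theorem [Sh] and to the essential spectral gap of DeWitt–Dolgopyat on compact manifolds [DD]. The proof uses an elementary part of the operator calculus of [NV].

**Lemma 3.2.** *Let $\xi_i\in L^2(X)$ be unit vectors with $\pi(g)\xi_i-\xi_i\to0$ for all $g$ in a Zariski-dense subgroup $\Gamma$. Then $\Phi_{r_i}\xi_i-\xi_i\to0$ for every sequence $r_i\to0$.*

*Proof.* For a real Schwartz function $a(\zeta)=\int\check a(v)e^{i\langle\zeta,v\rangle}dv$ on $\mathfrak g$, define the self-adjoint operator $\operatorname{Op}_r(a)=\int\check a(v)\pi(\exp rv)\,dv$. Conjugation by $\pi(g)$ replaces $a$ by $a\circ{}^t\!\operatorname{Ad}g$. Moreover
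$$\operatorname{Op}_r(a)^2=\operatorname{Op}_r(a^2)+O_a(r^{1/2}).$$
To see this, restrict the double integral to $|v|,|v'|\le r^{-1/10}$ and set $\exp(rv)\exp(rv')=\exp(rv'')$. Then $v'=v''-v+O(r^{4/5})$, with Jacobian $1+O(r^{4/5})$.

Choose $r_i'<r_i$ so small that $\operatorname{Op}_{r_i'}(\chi)\xi_i-\chi(0)\xi_i\to0$ for every Schwartz function $\chi$. For $a\in C_c^\infty(\mathfrak g\smallsetminus0)$, put
$$W_i(a)=\int_{r_i'}^{r_i}\operatorname{Op}_r(a)\frac{dr}r.$$
Then $W_i(a^2)\ge-o(1)$. If $a$ is radial, write $a=-\langle\zeta,\nabla\chi\rangle$ with $\chi\in C_c^\infty(\mathfrak g)$ radial and constant near $0$. Then
$$W_i(a)=\operatorname{Op}_{r_i'}(\chi)-\operatorname{Op}_{r_i}(\chi).\tag{4}$$
This has norm at most $2\|\check\chi\|_1$, a bound unchanged by dilating $a$.

For general $a$, take a radial $a_0\in C_c^\infty(\mathfrak g\smallsetminus0)$ equal to $1$ on its support. The functions $Ca_0^2\pm a$ are smooth squares if $C>\|a\|_\infty$. So is $a+\varepsilon a_0^2$ if $a\ge0$. Hence $W_i(a)$ is bounded, and an ultrafilter limit of $\langle W_i(a)\xi_i,\xi_i\rangle$ defines a positive Radon measure $\mathfrak m$ on $\mathfrak g\smallsetminus0$. It is $\Gamma$-invariant and has uniformly bounded mass on dyadic shells.

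If $\mathfrak m\ne0$, normalize its restrictions to $\{t^{-1}\le|\zeta|\le t\}$, project them to $\mathbb P(\mathfrak g)$, and let $t\to\infty$. Any limit is $\Gamma$-invariant. This contradicts Furstenberg's lemma, as $\Gamma$ is unbounded and strongly irreducible. So $\mathfrak m=0$.

By (4), $\langle\operatorname{Op}_{r_i}(\chi)\xi_i,\xi_i\rangle\to\chi(0)$ for all $\chi$ as above. These functions are dense among radial Schwartz functions for the norm $\|\check\chi\|_1$. Taking $\check\chi=\phi$ gives $\langle\Phi_{r_i}\xi_i,\xi_i\rangle\to1$. ∎

### 3.3 The Hölder estimate

**Proposition 3.3.** *We have $\omega_u(1)\ll\mathcal E(u)^{1/2}$. Moreover there is $\sigma\in(0,1]$ such that the seminorm $[u]=\sup_{t_0\le t\le1}t^{-\sigma}\omega_u(t)$ satisfies*
$$[u]\ll[(1-zP)u]+\mathcal E(u)^{1/2},$$
*uniformly in real $u\in L^2(X)$, $z\in[0,1]$ and $t_0\in(0,1)$.*

*Proof.* First, $R=P^m(1-\Phi_{r_0}^2)$ has norm at most some $\theta\in(0,1)$ for a suitable small $r_0$. Otherwise there are $r_i\to0$ and unit vectors $\xi_i$ with $\Phi_{r_i}\xi_i\to0$ and $\|P^m\xi_i\|\to1$. Along a subsequence, $\pi(g)\xi_i-\pi(g')\xi_i\to0$ for $\eta^{\otimes2}$-almost every $(g,g')$. This contradicts Lemmas 3.1 and 3.2.

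For some $C\ge1$ and all $t\le r\le1$ we have
$$\omega_{Rw}\le C\omega_w,\quad \|Rw\|_2\ll\omega_w(1),\quad\|w-\Phi_rw\|_2\le\omega_w(r),\quad\omega_{\Phi_rw}(t)\ll\tfrac tr\,\omega_w(r).$$
The last bound holds because, for $|v|\le t$, the operator $(\pi(\exp v)-1)\Phi_r$ is given by a measure of total mass zero and total variation $O(t/r)$ in a ball of radius $2r$.

Let $j\ge1$, $t\in[t_0,1]$ and $r=t(C/\theta)^j$. If $r\le1$, split $w$ into $\Phi_rw$ and $w-\Phi_rw$. If $r>1$, use $\|R^jw\|_2\ll\theta^j\omega_w(1)$. In both cases $\omega_{R^jw}(t)\ll\theta^jr^\sigma[w]$. Choose $\sigma$ with $\theta(C/\theta)^\sigma<1$. Then $\sum_j[R^jw]\ll[w]$.

With $F=(1-z^mP^m)u$, we have
$$u=\sum_{j\ge0}(z^mR)^j\big(F+z^mP^m\Phi_{r_0}^2u\big).$$
Since $[P^m\Phi_{r_0}^2u]\ll\omega_u(1)$, it follows that
$$[u]\ll[(1-zP)u]+\omega_u(1),\qquad \omega_u(t)\ll\mathcal E(u)^{1/2}+t^\sigma\omega_u(1).\tag{5}$$
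For the second bound, take $z=1$ and use $\|F\|_2\ll\mathcal E(u)^{1/2}$.

It remains to prove the first assertion. Suppose $\omega_{u_i}(1)=1$ and $\mathcal E(u_i)\to0$. By (5), a subsequence of the functions $g\mapsto\|\pi(g)u_i-u_i\|_2$ converges locally uniformly. The limit $\ell$ is continuous, symmetric, subadditive and non-zero, and it vanishes on $\Gamma_\mu$. Take a loxodromic $\gamma\in\Gamma_\mu$ [BQ2, Chapter 6]. As $\ell(\gamma g\gamma^{-1})=\ell(g)$, the function $\ell$ vanishes on both horospherical subgroups of $\gamma$. These generate $G$, a contradiction. ∎

## 4. From positive to high dimension

This section proves the following estimate.

**Proposition 4.1.** *Let $\gamma,\varepsilon\in(0,1]$, $K\ge1$, and $M=(D+1)/\gamma$. There is an integer $N$ such that the following holds for all integers $L\ge N^4$. Let $(y_k)_{0\le k\le NL}$ be an $\eta$-walk, with any initial law, such that for all $k$, all $y\in X$ and all $\rho\ge e^{-ML}$,*
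$$\mathbb P(\iota(y_k)\le\rho)+\mathbb P(d(y_k,y)\le\rho)\le K\rho^\gamma.\tag{6}$$
*Then $\mathbb P(y_{NL}\in E)\le e^{-L/N^4}$ for every union $E$ of at most $e^{(D-\varepsilon)L}$ balls of radius $e^{-L}$.*

We first record the form in which it will be used.

**Corollary 4.2.** *Let $x$ be dispersive. There is $c>0$ such that for all $A,C>0$ and all large $n$, with $r=n^{-A}$, every $F:X\to[-1,1]$ with $\|F\|_2\le Cr^\sigma$ and $\operatorname{Lip}F\le C/r$ satisfies $\mathbb E|F(x_n)|\le r^c$.*

*Proof.* Let $L=\lceil2|\log r|\rceil$. Take a maximal $e^{-L}$-separated subset of $\{|F|\ge r^{\sigma/2},\ \iota\ge r\}$. The balls of radius $e^{-L}/2$ about its points are disjoint, have volume $\gg e^{-DL}$, and lie in $\{|F|\ge r^{\sigma/2}/2\}$. So it has $O(r^\sigma e^{DL})\le e^{(D-\sigma/3)L}$ points.

Apply Proposition 4.1 with $\varepsilon=\sigma/3$ and $\gamma=\alpha/2$ to the last $mNL=O(\log n)$ steps. Lemma 2.3 and Corollary 2.4 give (6), with $K$ independent of $A$. Therefore $\mathbb E|F(x_n)|\le r^{\sigma/2}+O(r^\alpha)+r^{2/N^4}$. ∎

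### 4.1 Convexity of Gaussian entropy

Let $Y$ be a bounded random vector in $\mathfrak g$ and $Z$ an independent standard Gaussian. For a symmetric matrix $\Theta$, let $p=e^\psi$ be the density of $W=e^\Theta Y+Z$. With $h$ denoting differential entropy, set
$$\varphi(\Theta)=h(W),\qquad\Sigma=I+\nabla^2\psi,\qquad\tau=\operatorname{tr}\Sigma/D.$$
Inside expectations, functions are evaluated at $W$. We identify $s\in\mathbb R$ with $sI$.

Up to sign, $\nabla\psi$, $\Sigma$ and $\nabla\Sigma$ are the first three conditional cumulants of $Z$ given $W$. All their moments are therefore bounded independently of $Y$ and $\Theta$. Also $\Sigma=\operatorname{Cov}(Z\mid W)\ge0$ and $\mathbb E\tau\le1$.

For $B$ symmetric and commuting with $\Theta$, and $F$ polynomial, the derivatives in the direction $B$ are
$$\begin{aligned}\partial_B\varphi&=\mathbb E\operatorname{tr}(\Sigma B),\\ \partial_B\,\mathbb EF(\Sigma)&=\mathbb E\,F'(\Sigma)[B\Sigma+\Sigma B-2\Sigma B\Sigma]+\sum_{i,j}B_{ij}\,\mathbb E\,F''(\Sigma)[\partial_i\Sigma,\partial_j\Sigma].\end{aligned}\tag{7}$$
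Such identities are standard for Gaussian channels and in stochastic localization [PP, El]. To check them, let $\mathcal L=\sum B_{ij}\partial_i\partial_j$. The density $e^{\psi_t}$ of $e^\Theta Y+e^{-tB}Z$ has derivative $-\mathcal Lp$ at $t=0$. Hence $I+e^{-tB}\nabla^2\psi_t\,e^{-tB}$ has derivative
$$B\Sigma+\Sigma B-2\Sigma B\Sigma-\mathcal L\Sigma-2\langle B\nabla\psi,\nabla\rangle\Sigma.$$
Integration by parts gives (7).

Write $\operatorname{av}_J$ for the average over $s$ in an interval $J$. The next lemma says that distortion by $\eta$ increases entropy on average over scales, unless $\tau$ is mostly close to $0$ or $1$. This resembles the alternative between atomic and uniform components in Hochman's inverse theorem [Ho].

**Lemma 4.3.** *Let $|J|\ge1$ and $a=\operatorname{av}_J\mathbb E\|\Sigma^\circ\|^2$, where $\Theta=s$. There is $c_1>0$ such that, uniformly in $Y$,*
$$\operatorname{av}_J\int\big(\varphi(s-\Theta_g)-\varphi(s)\big)d\eta(g)\ge c_1a^2-O(1/|J|),\tag{8}$$
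$$\operatorname{av}_J\mathbb E\big[|\nabla\tau|^2+(\tau-\tau^2)^2\big]\ll a^{1/4}+|J|^{-1/2}.\tag{9}$$

*Proof.* By (7), at $\Theta=s+tB$,
$$\partial_t^2\varphi=2\,\mathbb E\operatorname{tr}(\Sigma B^2-\Sigma B\Sigma B)=\mathbb E\|[\Sigma,B]\|^2+\partial_s\,\mathbb E\operatorname{tr}(\Sigma B^2).$$
The last term has average $O(1/|J|)$. Apply Taylor's formula with $B=-\Theta_g$. The linear term integrates to zero by Lemma 3.1(2). So the left side of (8) equals $\int_0^1(1-t)b(t)\,dt+O(1/|J|)$, where
$$b(t)=\operatorname{av}_J\int\mathbb E\|[\Sigma,\Theta_g]\|^2d\eta(g),\qquad\text{computed at }\Theta=s-t\Theta_g.$$
The function $b$ is non-negative, uniformly bounded, and uniformly Lipschitz by (7). Hence the integral is $\gg b(0)^2$. Lemma 3.1(3) gives $b(0)\gg a$, proving (8).

Next, (7) gives
$$\partial_s\mathbb E\|\Sigma^\circ\|^2=4\,\mathbb E\langle\Sigma^\circ,\Sigma-\Sigma^2\rangle+2\,\mathbb E\|\nabla\Sigma^\circ\|^2.$$
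So $\operatorname{av}_J\mathbb E\|\nabla\Sigma^\circ\|^2\ll a^{1/2}+1/|J|$. The tensor $\nabla\Sigma$ is symmetric, whence $\sum_i\partial_i\Sigma^\circ_{ij}=(D-1)\partial_j\tau$. The same bound thus holds for $\operatorname{av}_J\mathbb E|\nabla\tau|^2$. Finally,
$$\partial_s\mathbb E\big[\tfrac{\tau^2}2-\tfrac{\tau^3}3\big]=2\,\mathbb E\big[(\tau-\tau^2)(\tau-\tau^2-\|\Sigma^\circ\|^2/D)\big]+\mathbb E\big[(1-2\tau)|\nabla\tau|^2\big].$$
Averaging, Cauchy–Schwarz and the moment bounds give (9). ∎

### 4.2 Entropy of a conditioned walk

Suppose Proposition 4.1 is false, and take a counterexample for each $N$. Until the end of Section 4, limits are taken as $N\to\infty$, along subsequences when needed. Set $n=NL$.

Let $\mathbb Q$ be the law of the initial point and increments, conditioned on $\{y_n\in E,\ \iota(y_n)\ge e^{-L}\}$. By (6), $\mathbb Q\le2e^{L/N^4}\mathbb P$. We call a probability $\mathbb Q'$ *admissible* if $\mathbb Q'\le C\mathbb Q$ with $C$ independent of $N$. Under such a law, all the $y_k$ lie in a compact set $\Omega$ on which $\iota\ge e^{-O(n)}$ and whose unit neighborhood has volume $e^{O(n)}$.

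Let $Z_L$ be $Z$ conditioned on $|Z|\le L$. For $y$ with law $\nu$ on $\Omega$, $s\in[L/2,ML]$ and $g\in S^m\cup\{1\}$, set
$$H(\nu;s,g)=h\big(y\exp(e^{-s}\operatorname{Ad}(g)Z_L)\big)+Ds,$$
with entropy relative to $\lambda$. For an admissible law, let $\nu_k$ be the law of $y_k$ and $H_k(s)=H(\nu_k;s,1)$. Bounding entropy by the logarithm of the volume of the support gives
$$H_n(s)\le O(L),\qquad\text{and}\quad H_n(s)\le(D-\varepsilon)L+o(L)\ \text{ if }s\le L.\tag{10}$$

**Lemma 4.4.** *There is $c_0>0$ with the following property. For an admissible law and a time $k$, there are a set $X'$ with $\nu_k(X\smallsetminus X')\le e^{-c_0L}$ and a bounded map $\Psi:X\to\mathfrak g$ such that, for every probability $\nu$ on $\Omega$ and $Y$ of law $\Psi_*\nu$,*
$$|H(\nu;s,g)-\varphi(s-\Theta_g)|\ll n\big(e^{-c_0L}+\nu(X\smallsetminus X')\big)^{1/2}.$$
*Also, if all balls of radius $Le^{-s}$ have $\nu_k$-mass at most $e^{-a}$, with $a=O(L)$, then $H_k(s)\ge a-O(1)$.*

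*Proof.* Let $\rho=e^{-L/5}$, and let $(z_j)$ be a maximal $\rho$-separated subset of $\Omega\cap\{\iota\ge10\rho\}$. For $t\in[\rho,2\rho]$, form the cells $B(z_j,t)\smallsetminus\bigcup_{i<j}B(z_i,t)$. Let $X'$ consist of the $y\in\Omega\cap\{\iota\ge10\rho\}$ with $|d(y,z_j)-t|>\rho^2$ for all $j$. The balls $B(z_j,3\rho)$ have bounded overlap. Averaging over $t$ and using (6), we can arrange
$$\nu_k(X\smallsetminus X')\ll\rho+e^{L/N^4}\rho^\gamma.$$

On the $j$-th cell, put $\Psi(z_j\exp v)=v+v_j$, where the $v_j$ are $1$-separated and of size $e^{O(n)}$. Put $\Psi=0$ elsewhere. On the union of the cells, $\Psi$ is injective with Jacobian $1+O(\rho)$.

For $y\in X'$, the ball $B(y,\rho^2)$ lies in one cell and contains the support of the noise. There, $u\mapsto\Psi(y\exp u)$ has derivative $I+O(\rho)$. So $\Psi(y\exp(e^{-s}\operatorname{Ad}(g)Z_L))$ is within $O(\rho L^2)$ of $\Psi(y)+e^{-s}\operatorname{Ad}(g)Z$ in total variation. As $\operatorname{tr}\Theta_g=0$,
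$$h(Y+e^{-s}\operatorname{Ad}(g)Z)+Ds=\varphi(s-\Theta_g).$$

All densities involved, including their parts coming from $X'$, satisfy $\int p\log^2p\ll n^2$. The inequality
$$|p\log p-p'\log p'|\le|p-p'|\,(1+|\log\max(p,p')|)$$
and Cauchy–Schwarz give $|h(p)-h(p')|\ll n\|p-p'\|_1^{1/2}$. This proves the first assertion. For the second, the part of the density coming from $X'$ is $O(e^{Ds-a})$. ∎

Let $b$ be the increment from $y_k$ to $y_{k+1}$. Let $\mathcal K_k$ be the relative entropy of the law of $(y_k,b)$ with respect to $\nu_k\otimes\eta$. By the chain rule, $\sum_k\mathcal K_k$ is at most the relative entropy of $\mathbb Q'$ with respect to $\mathbb P$. Hence
$$\sum_{k<n}\mathcal K_k\ll L/N^4,\qquad\sum_{k<n}\big(\mathcal K_k+\mathcal K_k^{1/4}+L^{-1}\big)=o(L),\tag{11}$$
the second bound following from concavity. Let $I_k(s)$ be the mutual information of $b$ and $y_{k+1}\exp(e^{-s}Z_L)$. At time $k$, the quantities of §4.1 refer to $Y=\Psi(y_k)$.

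**Lemma 4.5.** *For an admissible law and an interval $J\subseteq[L/2,ML]$ with $|J|\gg L$,*
$$\operatorname{av}_J(H_{k+1}-H_k)\ge c_1\big(\operatorname{av}_J\mathbb E\|\Sigma^\circ\|^2\big)^2+\operatorname{av}_JI_k-O\big(\mathcal K_k+\mathcal K_k^{1/4}+L^{-1}\big).$$

*Proof.* Let $\eta'$ be the law of $b$, and $\nu^g$ the law of $y_k$ given $b=g$. Since $yg\exp v=y\exp(\operatorname{Ad}(g)v)g$ and $\lambda$ is invariant,
$$H_{k+1}(s)=\int H(\nu^g;s,g)\,d\eta'(g)+I_k(s).$$
The data processing inequality gives $\int H(\nu^g;s,1)\,d\eta'\ge H_k(s)-\mathcal K_k$. Pinsker's inequality gives
$$\|\eta'-\eta\|+\int\|\nu^g-\nu_k\|\,d\eta'(g)\ll\mathcal K_k^{1/2}.\tag{12}$$

By (7), the difference $\varphi(s-\Theta_g)-\varphi(s)$ is bounded uniformly in the law of $Y$. On a mixture with weights $(t,1-t)$, it is affine up to the entropy of the weights, which is $O(\sqrt t)$. So it is uniformly $\frac12$-Hölder for total variation. Lemma 4.4 and (12) therefore yield
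$$\int\big(H(\nu^g;s,g)-H(\nu^g;s,1)\big)d\eta'=\int\big(\varphi(s-\Theta_g)-\varphi(s)\big)d\eta+O(\mathcal K_k^{1/4}+L^{-1}).$$
Now apply (8). ∎

### 4.3 Proof of Proposition 4.1

The proof relies on one more lemma.

**Lemma 4.6.** *There are an admissible law and a time $k$ such that $H_k(s)\ge Ds-o(L)$ for all $s\in[L/2,L]$.*

*Proof of Proposition 4.1.* Take this law and $J=[(1-\frac\varepsilon{2D})L,L]$. Sum Lemma 4.5 from time $k$ to time $n$ and use (11). We get $\operatorname{av}_JH_n\ge(D-\varepsilon/2)L-o(L)$, contradicting (10). ∎

*Proof of Lemma 4.6.* Work under $\mathbb Q$, with $J=[L,ML]$. At time $k$ and $\Theta=s$, set
$$\bar\tau_k(s)=\mathbb E\tau,\qquad\delta_k(s)=\mathbb E\big[\|\Sigma^\circ\|^2+|\nabla\tau|^2+(\tau-\tau^2)^2\big]+I_k(s)+\mathcal K_k.$$
We have $H_0\ge-O(1)$, $H_n\le O(L)$ and $n/L\to\infty$. So Lemma 4.5, (9) and (11) show that the average of $\delta_k(s)$ over $k<n$ and $s\in J$ tends to $0$. By (7), $\partial_s\varphi=D\bar\tau_k\le D$ and $|\partial_s\bar\tau_k|\ll\delta_k^{1/2}$.

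Suppose first that the average of $\bar\tau_k(s)$ tends to $0$. For some $k$, Lemma 4.4 and (6) then give
$$H_k(L)\ge H_k(ML)-o(L)\ge(D+1)L-o(L).$$
Since $\partial_s\varphi\le D$, the lemma follows.

Otherwise, set $T=m\kappa$. We can choose $k$ and $s\in[L+2T,ML]$ such that $\bar\tau_k(s)\ge\tau_0$ for a fixed $\tau_0>0$, and
$$\delta_k(s)+\delta_k(s-T)+\delta_k(s-2T)+|\bar\tau_k(s)-\bar\tau_k(s-2T)|\longrightarrow0.\tag{13}$$
We will show that the part of the law where $\tau$ is close to $1$ is almost invariant, and then apply Lemma 3.2.

Let $p_{s',g}$ be the density of $y_k\exp(e^{-s'}\operatorname{Ad}(g)Z_L)$, and $p_{s'}=p_{s',1}$. For sequences of non-negative functions, write $f\preceq f'$ if $\|(f-f')_+\|_1\to0$, and $f\simeq f'$ if $\|f-f'\|_1\to0$. Call $f$ *slow* if $f\simeq f'$ for some $f'$ with $\|\nabla f'\|_1=o(e^s)$.

The map $\Psi$ identifies $p_{s',g}$, up to $\simeq$, with the density of $Y+e^{-s'}\operatorname{Ad}(g)Z$. For functions $f\preceq p_{s',g}$ it also preserves slowness, in both directions. Indeed it is bi-Lipschitz on the cells, and one can cut off near their boundaries with gradient $O(\rho^{-2})=o(e^s)$. We therefore view such functions on either $X$ or $\mathfrak g$.

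For $s'\in\{s,s-2T\}$, put $f_{s'}=1_{\tau\ge1/2}\,p_{s'}$, with $\tau$ computed at scale $s'$. By (13), $f_{s'}\simeq\tau p_{s'}$. In the first two steps we rescale $\mathfrak g$ by $e^{s'}$.

*Step 1: $f_{s'}$ is slow.* Since $\Delta\psi=D(\tau-1)$, integration by parts gives
$$\mathbb E\,\tau|\nabla\psi|^2=-\mathbb E\langle\nabla\tau,\nabla\psi\rangle+D\,\mathbb E(\tau-\tau^2)\to0.$$
Hence $\|\nabla(\tau p)\|_1\le\mathbb E|\nabla\tau|+\mathbb E\,\tau|\nabla\psi|\to0$.

*Step 2: if $f$ is slow and $f\preceq p_{s'}$, then $f\preceq f_{s'}$.* For fixed $v\in\mathfrak g$, slowness gives $f\preceq\sqrt{p(\cdot+v)p(\cdot-v)}$. Let $Z'$ be a conditionally independent copy of $Z$ given $W$. Then
$$\frac{p(W+v)p(W-v)}{p(W)^2}=e^{-|v|^2}\,\mathbb E\big[e^{\langle v,Z-Z'\rangle}\mid W\big].$$
Moreover $\mathbb E[1_{\tau<1/2}|Z-Z'|^2]=2D\,\mathbb E[1_{\tau<1/2}\tau]\to0$. Both $Z$ and $Z'$ are Gaussian, so uniform integrability gives $\int_{\tau<1/2}f\le e^{-|v|^2/2}+o(1)$. Let $|v|\to\infty$.

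*Step 3: $f_s$ is almost invariant.* Write $f\cdot g$ for the push-forward of $f$ by $g$. We have $I_k(s-T)\to0$ and $\mathcal K_k\to0$. By Pinsker's inequality and (12), along a subsequence,
$$p_{s-T,g}\cdot g\simeq p_{s-T,g'}\cdot g'\qquad\text{for $\eta^{\otimes2}$-almost every }(g,g').$$
In $\mathfrak g$, one passes from $p_s$ to $p_{s-T,g}$, and from $p_{s-T,g'}$ to $p_{s-2T}$, by convolution with Gaussians of covariance $O(e^{-2s})$. These convolutions leave slow functions unchanged up to $\simeq$. So $f_s\preceq p_{s-T,g}$.

The slow function $f_s\cdot gg'^{-1}$ is then $\preceq p_{s-T,g'}$, hence $\preceq p_{s-2T}$, hence $\preceq f_{s-2T}$ by Step 2. Likewise $f_s\preceq f_{s-2T}$. By (13), $f_s$ and $f_{s-2T}$ have the same mass up to $o(1)$. Therefore
$$f_s\cdot gg'^{-1}\simeq f_{s-2T}\simeq f_s.$$

*Step 4: conclusion.* By Step 3 and Lemma 3.1(1), Lemma 3.2 applies to $\xi=(f_s/\|f_s\|_1)^{1/2}$. With $r=e^{-L/N}$, we get $\|\xi-\Phi_r\xi\|_2\to0$. On $\{\iota\ge3r\}$ we have $|\Phi_r\xi|\ll r^{-D/2}$. The complement has $p_s$-mass $O(e^{L/N^4}r^\gamma)=o(1)$. So $f_s$ has mass $o(1)$ on $\{f_s>r^{-2D}\}$, and the set $U=\{p_s\le r^{-2D}\}$ has $p_s$-mass at least $\tau_0/2$.

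Condition $\mathbb Q$ on $y_k\exp(e^{-s}Z_L)\in U$, using an auxiliary independent copy of $Z_L$. The resulting law $\mathbb Q'$ is admissible. As $s\geq L$, for $t\in[e^{-L},1]$,
$$\mathbb Q'(y_k\in B(y,t))\ll r^{-2D}(t+Le^{-s})^D\le e^{o(L)}t^D.$$
The last assertion of Lemma 4.4 finishes the proof. ∎

## 5. Recurrence criterion

### 5.1 From almost every point to a given point

Let $V_+,V_-\ge0$ be compactly supported Lipschitz functions with $V_++V_-\le1$. Attach to the walk a counter $(J_n)$ with $J_0=0$. Given the trajectory, its increments are independent. The increment $J_{n+1}-J_n$ equals $\pm1$ with probability $V_\pm(x_n)$, and $0$ otherwise. Put
$$\mathsf h(y)=\mathbb P_y\big(\sup_nJ_n=+\infty\big).$$

**Proposition 5.1.** *Assume $\|V_\pm\|_\infty$ are small enough. If $\mathsf h$ is $\lambda$-almost everywhere equal to a constant, then it equals this constant at every dispersive point.*

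*Proof.* Let $T_j$ be the first time the counter reaches $j\ge0$. For $z\in(0,1)$, let $u_j(y)=\mathbb E_y\,z^{T_j}$. Then $u_0=1$, and for $j\ge1$ we have $u_j=(\widehat Pu)_j$, where
$$(\widehat Pu)_j=z\big[(1-V_+-V_-)Pu_j+V_+Pu_{j-1}+V_-Pu_{j+1}\big].$$
Equivalently,
$$(1-zP)u_j=z\big[V_+P(u_{j-1}-u_j)+V_-P(u_{j+1}-u_j)\big].\tag{14}$$

For $j\geq1$ we have $0\le u_j\le\min(1,\sum_nz^nP^nV_+)$. So $u_j\in L^2$, and $\sup_j[u_j]$ is finite for each $z$ and $t_0$. Pairing (14) with $u_j$ gives $\mathcal E(u_j)\le\lambda(V_++V_-)$. Proposition 3.3 and the bound $\omega_{Vw}\le\|V\|_\infty\omega_w+\|w\|_\infty\omega_V$ give
$$\sup_j[u_j]\le C(\|V_+\|_\infty+\|V_-\|_\infty)\sup_j[u_j]+O_{V_\pm}(1).$$
The first term can be absorbed. Letting $t_0\to0$, we obtain $\omega_{u_j}(t)\ll t^\sigma$ for $t\le1$, uniformly in $j$ and $z$.

Let $x$ be dispersive and $r_n=n^{-A}$. Set $w^n_j=\Phi_{r_n}u_j-u_j$, so that $w_0^n=0$. For $j\ge1$, define
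$$F_{n,j}=w^n_j-(\widehat Pw^{n+1})_j=\Phi_{r_n}u_j-(\widehat P\,\Phi_{r_{n+1}}u)_j.$$
The first expression shows that $\|F_{n,j}\|_2\ll r_n^\sigma$. The second shows that $|F_{n,j}|\le1$ and $\operatorname{Lip}F_{n,j}\ll1/r_n$. Take $A=3/c$ in Corollary 4.2. Then $\mathbb E|F_{n,j}(x_n)|\le n^{-3}$ for large $n$, uniformly in $j$ and $z$.

Iterate $w^n=F_n+\widehat Pw^{n+1}$. The remainder tends to zero since $z<1$, and each step changes the index $j$ by at most one. Hence
$$\mathbb E|w_j^n(x_n)|\le\sum_{k\ge0}\ \sum_{i\ge1,\ |i-j|\le k}\mathbb E|F_{n+k,i}(x_{n+k})|\le\sum_{k\ge0}\frac{2k+1}{(n+k)^3}\ll\frac1n.$$
Let $z\to1$ and then $j\to\infty$. The functions $u_j$ converge boundedly and everywhere to $\mathsf h$. So
$$\mathbb E|\Phi_{r_n}\mathsf h(x_n)-\mathsf h(x_n)|\ll1/n.$$
By the Markov property, $\mathbb E\,\mathsf h(x_n)=\mathsf h(x)$. The function $\Phi_{r_n}\mathsf h$ is everywhere equal to the given constant. Let $n\to\infty$. ∎

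### 5.2 Proofs of the main results

**Lemma 5.2.** *Almost every point of $X$ is typical.*

*Proof.* If $\Lambda$ is a lattice, this follows from Moore's theorem and the random ergodic theorem. In rank one, the recurrence criterion of [B1] states that the walk and the geodesic flow are either both recurrent and ergodic, or both transient. In the first case, apply Hopf's ratio ergodic theorem [Aa, §2.2].

There remains the case of higher rank and infinite volume. Property (T) and Proposition 3.3 give $\|u\|_2^2\ll\omega_u(1)^2\ll\mathcal E(u)$. For $V\in C_c(X)$ non-negative, $u=\sum z^nP^nV$ satisfies $z\mathcal E(u)\le\langle V,u\rangle$. So it stays bounded in $L^2$ as $z\to1$, and $\sum P^nV$ is finite almost everywhere. ∎

*Proof of Theorems A and B.* By Propositions 2.1 and 2.2, it suffices to show that a dispersive point $x$ is typical. We may multiply $V_\pm$ by a common small constant.

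First take $V_-=0$ and $V_+\ne0$. By Borel–Cantelli, $\mathsf h(y)=\mathbb P_y(\sum V_+(x_n)=\infty)$. By Lemma 5.2, this is almost everywhere $0$ if $X$ is transient, and almost everywhere $1$ if $X$ is recurrent. Proposition 5.1 gives the same value at $x$. Using countably many $V_+$, this settles the transient case, and the divergence of the sums in the recurrent case.

Now let $X$ be recurrent and $0<\lambda(V_+)<\lambda(V_-)$. When the sums $\sum_{k<n}V_\pm(x_k)$ diverge, the strong law for independent Bernoulli variables shows that they are almost surely equivalent to the numbers of upward and downward steps of the counter. So Lemma 5.2 gives $\mathsf h=0$ almost everywhere, and hence $\mathsf h(x)=0$. It follows that, almost surely from $x$,
$$\limsup_n\frac{\sum_{k<n}V_+(x_k)}{\sum_{k<n}V_-(x_k)}\le1.$$
Rescaling and exchanging the two functions gives the ratio limit for non-negative Lipschitz functions. Approximation from above and below by a countable family gives it simultaneously for all $f_1,f_2$. ∎

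*Proof of Corollary C.* Let $\nu$ be a stationary Radon measure as in the statement. Then $\nu$-almost every point is typical. The map $(x,(b_i))\mapsto(xb_1,(b_{i+1}))$ preserves $\nu\otimes\mu^{\otimes\mathbb N}$. It is conservative, because the Birkhoff sums of the integrable function $f_2$ diverge almost everywhere. In Hopf's theorem, the limit of the ratios has integral $\nu(f_1)$ against $f_2$. Here this limit is the constant $\lambda(f_1)/\lambda(f_2)$. So $\nu(f_1)=\nu(f_2)\lambda(f_1)/\lambda(f_2)$ for all $f_1\in C_c(X)$. ∎

## 6. Appendix: a residual set of exceptional points

We show that "dimension zero" in Theorem B cannot be replaced by "countable" or "meagre". Let $G=PSL_2(\mathbb R)$. Let $\mu$ be uniform on the generators of a non-elementary convex cocompact Schottky group $\Gamma$ with critical exponent less than $1/3$.

**Proposition 6.1.** *There is a transient quotient $X=\Lambda\backslash G$ such that, for $x$ in a dense $G_\delta$ set, the orbit $x\Gamma$ is not discrete and $(x_n)$ almost surely accumulates at $x$.*

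*Proof.* Fix $o\in\mathbb H^2$, write $|g|=d(o,go)$, and set $\mathfrak p(\Delta)=\sum_{\gamma\in\Delta}e^{-|\gamma|/3}$. Let $(U_k)$ be a basis of open sets of $G$. Starting from $\Lambda_0=\Gamma$, we construct increasing finitely generated groups $\Lambda_k$ and elements $h_k\in U_k$ with two properties:

* $\Lambda_{k+1}$ contains a finite index subgroup of $h_k\Gamma h_k^{-1}$;
* $\mathfrak p(\Lambda_{k+1})\le\mathfrak p(\Lambda_k)+2^{-k}$.

The limit set of $\Lambda_k$ has Hausdorff dimension at most $1/3$, and the limit set $\mathscr L$ of $\Gamma$ has box dimension less than $1/3$ [Su]. So for all $h$ outside a set of dimension at most $2+2/3$, the set $h\mathscr L$ misses the limit set of $\Lambda_k$ and all its own translates by $\Lambda_k\smallsetminus\{1\}$. Choose such an $h=h_k\in U_k$.

With $O=h\Gamma h^{-1}o$, the Gromov products at $o$ between $O$ and $\bigcup_{l\in\Lambda_k\smallsetminus\{1\}}lO$ are then bounded. The usual estimate for broken geodesics gives a constant $C$ such that
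$$|l_0\gamma_1l_1\cdots\gamma_rl_r|\ge\sum|l_i|+\sum|\gamma_i|-Cr$$
whenever $l_i\in\Lambda_k$, the elements $l_1,\dots,l_{r-1}$ are non-trivial, and the $\gamma_i\in h\Gamma h^{-1}$ are long enough.

By residual finiteness, $h\Gamma h^{-1}$ has a finite index subgroup $\Gamma'$ with $t=\mathfrak p(\Gamma')-1$ arbitrarily small. Set $\Lambda_{k+1}=\langle\Lambda_k,\Gamma'\rangle$. Then
$$\mathfrak p(\Lambda_{k+1})\le\mathfrak p(\Lambda_k)\sum_{r\ge0}\big(e^{C/3}\,t\,\mathfrak p(\Lambda_k)\big)^r,$$
which completes the induction for small $t$.

The union $\Lambda$ satisfies $\mathfrak p(\Lambda)<\infty$. So it is discrete, and $X$ is transient by the Hopf–Tsuji–Sullivan theorem. The points $\Lambda h_k$ are dense and have finite $\Gamma$-orbits. They therefore belong to each of the open sets
$$\big\{x:\ \mathbb P(\exists n\ge j,\ d(x_n,x)<1/j)>1-1/j\big\}.$$
On the intersection of these sets, $(x_n)$ almost surely accumulates at $x$. A generic $x$ also has trivial stabilizer in $\Gamma$. Since the walk on $\Gamma$ is transient, such a point is not isolated in its orbit. ∎
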